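# The growth of hyperbolic manifold groups of rank $r$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to an additive constant, the minimal exponential growth rate of the fundamental group of a hyperbolic manifold. If $M$ is a complete hyperbolic $n$-manifold and $\pi_1(M)$ has finite rank $r\ge1$, this rate lies between $2r-C$ and $2r-1$, where $C$ depends only on $n$. The same holds in pinched negative curvature, and for the subgroups of any given torsion-free word-hyperbolic group. No assumption is made about freeness, homology, volume or injectivity radius. As a consequence we obtain a "$\log(2k-C)$" displacement inequality for arbitrary subgroups of rank $k$.

## 1. Introduction

The *growth rate* of a finite subset $S$ of a group is $\omega(S)=\lim_{\nu\to\infty}|B_\nu|^{1/\nu}$, where $B_\nu$ is the set of products of at most $\nu$ elements of $S\cup S^{-1}$. The *minimal growth rate* $\omega(\Gamma)$ of a finitely generated group $\Gamma$ is the infimum of $\omega(S)$ over its finite generating sets. The *rank* of $\Gamma$ is the least cardinality of a generating set. A group of rank $r\ge1$ satisfies $\omega(\Gamma)\le 2r-1$, with equality if it is free.

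The problem of estimating $\omega(\Gamma)$ for fundamental groups goes back to Gromov [15, Chapter 5], who used it to bound the entropy of Riemannian metrics. Grigorchuk and de la Harpe [14] asked when a group grows almost as fast as the free group with the same number of generators. For non-elementary hyperbolic groups, $\omega(\Gamma)$ is greater than $1$ by [17] and is attained by [13]. For discrete groups in pinched negative curvature that are not virtually nilpotent, it is bounded away from $1$ by [6].

The known lower bounds that become large involve quantities other than the rank. Wilson [23] proved Gromov's conjecture that deficiency $d$ implies $\omega(\Gamma)\ge2d-1$, but closed hyperbolic $3$-manifold groups have deficiency $0$. Shalen and Wagreich [21] bounded the growth of $3$-manifold groups below in terms of mod $p$ homology, which may vanish when the rank is large.

We will show that in negative curvature the trivial upper bound is correct to within a bounded error.

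**Main Theorem 1.1.** *For every $n\ge2$ and $b\ge1$ there is a number $C$ with the following property. If $M$ is a complete Riemannian $n$-manifold with sectional curvatures in $[-b^2,-1]$, and $\Gamma=\pi_1(M)$ has finite rank $r\ge1$, then*
$$2r-C\le\omega(\Gamma)\le 2r-1.$$
*Similarly, for every torsion-free word-hyperbolic group $G$ there is a number $C$ such that these inequalities hold for every subgroup $\Gamma\le G$ of finite rank $r\ge1$.*

For $n=2$ more precise results are known. The closed orientable surface group of genus $g\ge2$ has $\omega\ge4g-3$ by [16, VII.15], and Fujiwara, Kim and Tanaka [12] recently improved this to $\omega>4g-1-2/(2g-1)$. These proofs depend on the freeness of subgroups of infinite index. For closed hyperbolic $3$-manifolds we know of no earlier lower bound that is even proportional to the rank.

The closest precedent for the second assertion is the work of Arzhantseva and Lysenok [2]. They showed that, among the sets generating non-elementary subgroups of a fixed hyperbolic group, $\omega(S)$ tends to infinity with $|S|$. Related inequalities appear in [8] and [9]. The estimate of [2] is stated as linear in $|S|$, but a linear estimate requires some restriction on $S$: in a free group with basis $\{a,c\}$, the set $\{a,a^2,\dots,a^N,c\}$ has growth rate $1+2\sqrt N$. The bound $\omega(S)\ge(\alpha|S|)^{1/2}$ of Delzant and Steenbock [10], in which $\alpha$ depends on $G$, therefore has the correct order in terms of cardinality. Our theorem gives a linear bound, with the optimal coefficient, when cardinality is replaced by rank.

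The theorem has the following geometric consequence.

**Corollary 1.2.** *Let $M$ be a closed $n$-manifold that admits a hyperbolic metric. Give $M$ an arbitrary Riemannian metric, with volume entropy $h$. If a set of loops of length at most $\lambda$, based at one point, generates a subgroup of rank $k$, then $e^{h\lambda}\ge2k-C$, where $C$ depends only on $n$. In particular,*
$$\operatorname{rank}\pi_1(M)\le\tfrac12\left(e^{2h\operatorname{diam}M}+C\right).$$

For free subgroups, the inequality $e^{h\lambda}\ge 2k-1$ is the curvature-free form [3] of the $\log(2k-1)$ Theorem of [1]. Thus in that form the hypothesis of freeness can be dropped, at the cost of replacing $1$ by $C$.

Torsion must be excluded from the Main Theorem, since the free product of $r$ groups of order $2$ is Fuchsian and has growth rate at most $r-1$. Nor does the error tend to zero in general: the free product of $r/2$ copies of $\mathbf Z^2$ is Kleinian and has $\omega<2r-2$. We do not know whether $\omega(\Gamma)=2r-1-o(1)$ in the absence of cusps. We have not estimated $C$, and the theorem gives no information when the rank is small.

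The proof occupies Sections 2–5. We regard the cosets of maximal elementary subgroups as the "lines" of an incidence geometry on $\Gamma$. From an arbitrary generating set we extract a subset $T$ of $k\ge r$ elements, in which no element is a word in the others and few elements are collinear. We then count shortlex geodesic words in $T$, adding one letter at a time. Of the $2k-1$ reduced extensions of a word, some are lost to short relations and some to long ones. The short relations can be counted directly.

The long relations are the real difficulty, because the generators may move points by arbitrarily large and very different distances. Such a relation consists of two words $u$ and $v$ with the same value, and we study the "offsets" $v_l^{-1}u_l$ between their prefixes of length $l$. The Collision Lemma, proved in Section 3, is used to show that if long relations are frequent, then a single offset occurs with probability at least $k^{-\gamma}$, where $\gamma$ does not depend on $l$. The Ladder Lemma, proved in Section 4, shows that this is impossible when $l$ is large.

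The Collision Lemma is in the spirit of Razborov's product theorem [19] and its extension in [10], where coincidences among products are also traced to periodicity. It differs in describing the coincidences themselves. Its losses are independent of all displacements and of the size of one of the two factors, and this is what permits an additive error. We borrow the commutator argument of Lemma 2.4 from [18], the use of random orderings to construct trees from [11], the decomposition into heavy paths from [22], and the letter-by-letter count from the theory of pattern avoidance (see [20]).

## 2. Preliminaries

**Definition 2.1.** Fix $\delta>\varepsilon>0$ and an integer $Q\ge2$. An isometric action of a non-trivial torsion-free group $\Gamma$ on a geodesic space $X$ will be called *admissible* if the following conditions hold.

1. Geodesic triangles in $X$ are $\delta$-thin, and every set of diameter at most $R$ is a union of at most $Q^{R+1}$ sets of diameter at most $\varepsilon$.
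2. There is a conjugation-invariant family $\mathcal E$ of non-trivial amenable subgroups such that each non-trivial element of $\Gamma$ lies in exactly one member. Each member is its own normalizer, and its finitely generated subgroups have rank at most $Q$.
3. For each $p\in X$, the elements that move $p$ by at most $\varepsilon$ lie in one member of $\mathcal E$.

**2.2.** Both settings of the Main Theorem give admissible actions. A torsion-free hyperbolic group acts admissibly on a Cayley graph, with $\varepsilon=1/2$ and with $\mathcal E$ the family of maximal cyclic subgroups.

Now let $X$ be the universal cover of a manifold $M$ as in the Main Theorem. Condition (1) follows from comparison geometry. The fixed sets at infinity of two non-trivial deck transformations are equal or disjoint [7, §3.1], and we let $\mathcal E$ consist of the stabilizers of these sets. Each stabilizer is its own normalizer, and is infinite cyclic or parabolic.

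The Margulis Lemma [4, §9] provides $\varepsilon$ such that the elements moving a point by at most $\varepsilon$ generate a group with a nilpotent subgroup of bounded index. Here $\varepsilon$ and the bound depend only on $n$ and $b$. Such a group lies in a member of $\mathcal E$, which gives (3).

Finitely many elements of a parabolic group all move some point by less than $\varepsilon$, so the group they generate has a nilpotent subgroup of bounded index. This subgroup is finitely generated, torsion-free and of cohomological dimension at most $n$, and hence has rank at most $n$. This gives (2). The numbers $\delta,\varepsilon,Q$ depend only on $n$ and $b$.

From now on we fix an admissible action and a base point $o\in X$. A *constant* is a positive number depending only on $\delta,\varepsilon,Q$, and $O(\cdot)$ refers to such constants. Any further dependence is shown by a subscript.

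**2.3.** A *line* is a left coset of a member of $\mathcal E$. Left translates, right translates and inverses of lines are lines. Two distinct lines have at most one common point. A finite subset of a line generates a group of rank at most $Q+1$.

If $E\in\mathcal E$ and $gEg^{-1}\cap E\ne\{1\}$, then $g\in E$ by 2.1(2). In particular $E$ contains the centralizer of each of its non-trivial elements. It follows that the solutions $z$ of any one of the following equations lie on a line:
$$zEz^{-1}=E'\quad(E,E'\in\mathcal E),\qquad zgz^{-1}=h\quad(g\ne1),\qquad zgz=h.$$
For the last equation, note that $(zg)^2=hg$. Thus $zg=1$ if $hg=1$, and otherwise $zg$ lies in the member of $\mathcal E$ containing $hg$.

**Lemma 2.4.** *There is a constant $\Lambda$ such that, whenever $\ell=d(p,q)\ge\Lambda$, the elements of $\Gamma$ that move both $p$ and $q$ by at most $\ell/\Lambda$ lie in one member of $\mathcal E$.*

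*Proof.* Let $\alpha:[-\ell/2,\ell/2]\to X$ be a geodesic from $p$ to $q$, with $\ell$ large. Suppose that an isometry $f$ moves $p$ and $q$ by at most $\ell/100$. Since quadrilaterals are thin, there is $\tau$ with $|\tau|\le\ell/50$ such that $f^{\pm1}\alpha(t)$ is within $O(1)$ of $\alpha(t\pm\tau)$ for $|t|\le\ell/4$. A commutator of two such isometries therefore moves $\alpha(t)$ by $O(1)$ for $|t|\le\ell/10$.

Let $g,h$ be non-trivial elements as in the statement, and put $m=\alpha(0)$. For $0\le i\le\Lambda/100$, the element $c_i=g^ihg^{-i}h^{-1}$ moves each of $m$, $g^{-1}m$, $h^{-1}m$ by an amount bounded independently of $\Lambda$. If $\Lambda$ is large, 2.1(1) gives $i\ne i'$ such that $c=c_i^{-1}c_{i'}$ moves all three points by at most $\varepsilon$.

If $c=1$, then $h$ commutes with $g^{i-i'}$. If $c\ne1$, then $c$, $gcg^{-1}$ and $hch^{-1}$ lie in one member of $\mathcal E$ by 2.1(3). In both cases 2.3 shows that $g$ and $h$ lie in the same member. ∎

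In a rooted tree we picture the root at the top, and write $v\wedge v'$ for the lowest common ancestor of $v$ and $v'$. The *median* of three vertices, not necessarily distinct, is the vertex common to the three paths joining them.

**Lemma 2.5.** *There is a random tree, rooted at $o$ and with vertices in $X$, together with a map $\xi\mapsto\hat\xi$ from $X$ to its vertex set, having the following properties.*

1. *We have $d(\xi,\hat\xi)=O(1)$. Distance from $o$ increases along descending paths, and the ancestors of a vertex $v$ lie within $O(1)$ of a geodesic from $o$ to $v$.*
2. *There is a constant $c$ such that, for all $\xi,\zeta\in X$ and $\Delta>0$, with probability at least $1-O(e^{-c\Delta})$ every vertex of the path from $\hat\xi$ to $\hat\zeta$ lies within $\Delta$ of every geodesic from $\xi$ to $\zeta$.*

*Proof.* For each $\xi$ choose a unit speed geodesic $t\mapsto\xi(t)$ from $o$ to $\xi$. Write $(\xi|\zeta)$ for the Gromov product at $o$, so that $d(\xi(t),\zeta(t))\le\delta$ for $t\le(\xi|\zeta)$.

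Put $R=10\delta$. Let $V_l$ be a maximal $\delta$-separated subset of the sphere of radius $lR$ about $o$, and give the finite sets $V_l$ independent, uniformly random orderings. If $d(o,z)\ge lR$, let $\pi_l(z)$ be the first point of $V_l$ within $2\delta$ of $z(lR)$. Declare the parent of $v\in V_{l+1}$ to be $\pi_l(v)$, and set $\hat\xi=\pi_l(\xi)$ for $l=\lfloor d(o,\xi)/R\rfloor$.

Let $\xi_l\in V_l$ be the ancestor of $\hat\xi$ at level $l$. If $\xi_{l+1}$ is within $3\delta$ of $\xi((l+1)R)$, then $(\xi_{l+1}|\xi)\ge lR$, and so $\xi_l$ is within $3\delta$ of $\xi(lR)$. By downward induction this holds at every level. The same induction applies to the ancestors of any vertex, and (1) follows.

Now suppose that $(l+1)R\le(\xi|\zeta)$. Then $d(\xi_{l+1},\zeta_{l+1})\le7\delta$, so $\xi_{l+1}(lR)$ and $\zeta_{l+1}(lR)$ are within $\delta$ of each other. The two sets of candidates for $\xi_l$ and $\zeta_l$ therefore have a common point, and they have $O(1)$ points in all. Hence, conditionally on the orderings of $V_{l+1},V_{l+2},\dots$, the probability that $\xi_l=\zeta_l$ is at least a constant.

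It follows that $d(o,\hat\xi\wedge\hat\zeta)\ge(\xi|\zeta)-t$, except with probability exponentially small in $t$. When this inequality holds, each vertex of the path is within $3\delta$ of a point $\xi(s)$ or $\zeta(s)$ with $s\ge(\xi|\zeta)-t$. Such a point is within $t+\delta$ of every geodesic from $\xi$ to $\zeta$. This proves (2). ∎

**Definitions 2.6.** A finite set $T\subset\Gamma$ is *irredundant* if none of its elements lies in the subgroup generated by the others. Then $A=T\cup T^{-1}$ has $2|T|$ elements, and no generator occurs exactly once in a word that represents $1$.

Order $A$, and order words first by length and then lexicographically. The first word representing a given element of $\langle T\rangle$ is called *normal*. Normal words are reduced and geodesic, and their subwords are normal. We use the same symbol for a word and for the element it represents.

## 3. The Collision Lemma

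Suppose that in a finite rooted tree we choose one child of each vertex that has children. The edges leading to the chosen children divide the vertices into descending paths, which we call *chains*. We say that a vertex $v$ *turns at* $f$ if $f$ is the last vertex of some chain on the path from the root to $v$.

**Lemma 3.1.** *Let $v_1,\dots,v_s$ be vertices, not necessarily distinct. Suppose that for all $b\ne b'$ the path from the root to $v_b\wedge v_{b'}$ meets at most $\lambda$ chains, and that $s\ge6\lambda+6$. Then there are an index $a$ and vertices $m,f,n$, lying on one chain in weakly descending order, such that:*

- *$v_a$ turns at $f$;*
- *each of $m,n$ is the median of three vertices $v_b$ with $b\ne a$, repetitions allowed;*
- *$m$ has the form $v_b\wedge v_{b'}$ with $b\ne b'$.*

*Proof.* We count the $v_b$ with multiplicity. Let $t$ be their lowest common ancestor. Suppose first that the subtree at each child of $t$ contains at most $s/3$ of them. Then some $v_a$ turns at $t$. The other $s-1$ do not fit into two of these subtrees, so $t$ is a median of three of them. We take $m=f=n=t$.

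Otherwise the subtree at some child of $t$ contains the $v_b$ for $b$ in a set $J$ with $|J|>2\lambda+2$, and omits some $v_c$. For $b,b'\in J$, the vertex $v_b\wedge v_{b'}$ is the median of $v_b,v_{b'},v_c$. From now on we use only indices in $J$.

Consider a vertex $f=v_b\wedge v_{b'}$, with $b\ne b'$, whose subtree contains at least three of our vertices. At least one of them turns at $f$. If two or more do, then we can choose $v_a$ turning at $f$ so that $f$ is the lowest common ancestor of two others. In that case we take $m=n=f$.

We may therefore assume that exactly one turns at each such $f$, the others passing to the chosen child. Starting at the lowest common ancestor of all the $v_b$ with $b\in J$, we obtain strictly descending vertices $f_1,\dots,f_{|J|-2}$ and distinct indices $a_e$ such that $v_{a_e}$ turns at $f_e$. If $b,b'$ are the two remaining indices, then $f_e=v_{a_e}\wedge v_b$, and every $f_e$ lies above $v_b\wedge v_{b'}$. Since $|J|-2>2\lambda$, three consecutive vertices $f_{e-1},f_e,f_{e+1}$ lie on one chain. These serve as $m,f,n$, with $a=a_e$. ∎

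**Lemma 3.2 (Collision Lemma).** *Let $I$ and $B\subset\Gamma$ be non-empty finite sets, let $x,x':I\to\Gamma$ be maps, and let $K\ge\max(2,\log|I|)$. Let $(i,y,i',y')$ be a random element of $(I\times B)^2$ such that*
$$x(i)\,y=x'(i')\,y'.$$
*Suppose that each of $(i,y)$ and $(i',y')$ takes any given value with probability at most $K/(|I||B|)$. Then there are $E\in\mathcal E$ and an event of probability at least $K^{-O(1)}$ on which either $x'(i')E$ is a function of $i$, or $x(i)E$ is a function of $i'$.*

*Proof.* After replacing $K$ by a fixed power and rounding up, we may assume that it is a large integer. Put $N=|I|$ and $\theta=K^{-40}$. Choose $\Delta=O(\log K)$, larger than the bounds in 2.5(1), so that the probability of failure in 2.5(2) is at most $\theta$.

A triple $(i,y_1,y_2)\in I\times B^2$ determines the pair of points $x(i)y_1o$, $x(i)y_2o$, and a similar pair for $x'$. Fix a tree for which the conclusion of 2.5(2) fails for a proportion at most $2\theta$ of the triples, both for $x$ and for $x'$.

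For each $(i,y)\in I\times B$, place a mass $1/|B|$ at the vertex associated with $x(i)yo$, and another at the vertex associated with $x'(i)yo$. We keep only the finite subtree spanned by these vertices and the root. The *weight* of a vertex is the total mass of its subtree. Form chains by choosing children of greatest weight. The weight is at least halved whenever a descending path changes chains. Hence the path from the root to a vertex of weight at least $\theta$ meets at most $1+\log_2(2N/\theta)\le2K$ chains.

Call a triple *bad* (for $x$) if the conclusion of 2.5(2) fails for it, or if the lowest common ancestor of its two vertices has weight less than $\theta$. For given $i$ and $y_1$, the second condition confines the second vertex to a fixed subtree of mass less than $\theta$, and so holds for at most $\theta|B|$ values of $y_2$. The proportion of bad triples is thus at most $3\theta$.

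Let $\xi=x(i)yo=x'(i')y'o$ be the random point. We claim:

**3.2.1.** *Let $\mathcal A$ be an event of probability $\eta\ge K^{-14}$. There are points $p,q\in X$, vertices $m_i,n_i$ depending only on $i$, and a subevent of probability at least $\eta^7K^{-14}$ on which the following holds. The vertices $m_i,n_i$ lie on one chain in weakly descending order, and are within $O(\Delta)$ of $x(i)p$ and $x(i)q$ respectively. The weight of $m_i$ is at least $\theta$, and $\hat\xi$ turns at a vertex of the path from $m_i$ to $n_i$.*

To prove 3.2.1, condition on $\mathcal A$ and put $s=18K$. Sample $i$, and then sample $y_1,\dots,y_s$ independently from the law of $y$ given $i$. Call a value of $i$ *common* if its probability is at least $1/(4N)$. Then $i$ is common with probability at least $3/4$. For a common value of $i$, the law of $y$ is at most $4K/\eta$ times the uniform law. The probability that $i$ is common and some triple $(i,y_b,y_{b'})$ with $b\ne b'$ is bad is therefore at most
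$$s^2\cdot4(K/\eta)^2\cdot3\theta\le1/4.$$

Thus, with probability at least $1/2$, the index $i$ is common and none of these triples is bad. Lemma 3.1 then applies to the vertices associated with the points $x(i)y_bo$. Each of the two medians that it provides is within $\Delta$ of all three sides of the corresponding triangle in $X$. It is therefore within $O(\Delta)$ of the image under $x(i)$ of a center of the triangle formed by the three points $y_bo$.

There are at most $s^7$ choices for the index $a$ and the two triples of indices. Fix the most likely choice. The triples involve at most six of the $y_b$. If we replace these by uniform elements of $B$, independent of each other and of $(i,y_a)$, the probability of the configuration is still at least $\frac12s^{-7}(4K/\eta)^{-6}$. We may fix their values so that this bound persists. Let $p,q$ be centers of the two triangles so determined, and let $m_i,n_i$ be the two medians. Multiplying by $\eta$ to undo the conditioning, we obtain 3.2.1.

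Apply 3.2.1 to the whole probability space, and then apply its analogue for $x'$ to the resulting event. We obtain an event of probability at least $K^{-112}$ on which both conclusions hold, with data $p,q,m_i,n_i$ and $p',q',m'_{i'},n'_{i'}$. Put $\ell=d(p,q)$ and $\ell'=d(p',q')$.

Let $\Pi$ and $\Pi'$ be the chains containing $m_i$ and $m'_{i'}$. Both meet the path from the root to $\hat\xi$. After halving the probability, and exchanging the roles of $x$ and $x'$ if necessary, we may assume that at every outcome either $\Pi'$ comes strictly before $\Pi$ on this path, or $\Pi'=\Pi$ and $\ell'\ge\ell$.

Let $z$ be the last vertex of $\Pi'$ on the path from the root to $m_i$. For a given $i$ there are at most $2K$ possibilities for $(\Pi',z)$. If $\Pi'\ne\Pi$, then $\hat\xi$ turns at $z$, so $z$ lies between $m'_{i'}$ and $n'_{i'}$. If $\Pi'=\Pi$, then $z=m_i$ is within $\ell+O(\Delta)$ of the vertex of $\Pi'$ at which $\hat\xi$ turns. In either case 2.5(1) shows that $x'(i')p'$ and $x'(i')q'$ lie in a set $U$, determined by $(\Pi',z)$, which is the $O(\Delta)$-neighborhood of a geodesic segment of length $O(\ell'+\Delta)$.

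If $\ell'$ exceeds a large constant multiple of $\Delta$, cover $U$ by $O(1)$ sets of diameter at most $\ell'/\Lambda$, and let $E$ be the subgroup given by Lemma 2.4 for $p',q'$. Otherwise cover $U$ by $Q^{O(\Delta)}=K^{O(1)}$ sets of diameter at most $\varepsilon$, and let $E$ be given by 2.1(3) for $p'$. In both cases $E$ does not depend on the outcome. Moreover, if $g,h\in\Gamma$ send $p'$ into the same set of the cover, and do likewise for $q'$, then $gE=hE$.

Hence $x'(i')E$ takes at most $K^{O(1)}$ values for each $i$. Keeping the most likely value for each $i$ completes the proof. ∎

**Corollary 3.3.** *Let $I,B,x,K$ be as in Lemma 3.2. Suppose that $\mathcal S\subset I\times B$ has at least $|I||B|/K$ elements, and that $x(i)y\in B$ for all $(i,y)\in\mathcal S$. Then there is a line $L$ such that $x(i)\in L$ for at least $K^{-O(1)}|\mathcal S|$ of the pairs $(i,y)\in\mathcal S$.*

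*Proof.* Choose $(i,y)$ uniformly in $\mathcal S$. Then choose $(i',y')$ uniformly among the elements of $\mathcal S$ with the same product $g=x(i)y$, and let $N_g$ be the number of these. The joint law is symmetric. By Lemma 3.2 there are lines $L_i$ such that $x(i')\in L_i$ with probability $\eta\ge K^{-O(1)}$.

Since $g\in B$, the probability that $N_g<\eta|I|/(2K)$ is at most $\eta/2$. Since $y$ is determined by $i,i',y'$, it follows that
$$\frac\eta2\le\frac{2K}{\eta|I||\mathcal S|}\sum_{i\in I}\#\{(i',y')\in\mathcal S: x(i')\in L_i\}.$$
Some term of the sum is therefore at least $\eta^2|\mathcal S|/(4K)$. ∎

## 4. The Ladder Lemma

**4.1.** Throughout this section $T\subset\Gamma$ is an irredundant set of $k$ elements, at most $4\sqrt k$ of which lie on any line. We put $A=T\cup T^{-1}$, and denote by $\rho$ the norm of $\frac1{2k}\sum_{a\in A}a$ acting on $\ell^2(\Gamma)$.

**Lemma 4.2.** *There is a constant $\kappa$ such that $\rho\le k^{-\kappa}$ whenever $k$ exceeds a suitable constant.*

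*Proof.* Put $K=k^{3\kappa}$, and consider the graph on $\Gamma$ that joins $y$ to $ay$ for $a\in A$. If a finite set $B$ spans a subgraph of average degree at least $2k/K$, then Corollary 3.3, with $I=A$, gives a line containing at least $K^{-O(1)}k$ elements of $A$. For $\kappa$ small and $k$ large this contradicts 4.1.

Every finite subgraph can therefore be ordered so that each vertex has fewer than $2k/K$ later neighbors. Its adjacency matrix is then $U+U^{t}$, where $U$ has row sums at most $2k/K$ and column sums at most $2k$. By the Schur test $\|U\|\le2k/\sqrt K$. Thus $\rho\le2/\sqrt K\le k^{-\kappa}$. ∎

**4.3.** If $\Gamma$ acts on a set with amenable stabilizers, the associated permutation representation is weakly contained in the regular representation [5, Appendices F and G]. In particular, averaging over $A$ has norm at most $\rho$ in that representation.

Apply this to $\Gamma/E$ with $E\in\mathcal E$. If $a_1,\dots,a_t$ are independent and uniform in $A$, then for any $c_0,\dots,c_t\in\Gamma$ and any line $L$ we get
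$$\Pr(c_0a_1c_1\cdots a_tc_t\in L)\le\rho^t.\tag{4.3.1}$$
Likewise the Markov operator of the step $g\mapsto a^{-1}ga$ has norm at most $\rho$ on $\ell^2(\Gamma-\{1\})$. We will also need:

**4.3.2.** *The Markov operator of the step $g\mapsto aga$ has norm at most $\sqrt{2\rho}$ on $\ell^2(\Gamma)$.*

To prove 4.3.2, let $\varphi,\psi$ be non-negative unit vectors. Then
$$\Big(\mathbf E_a\sum_g\varphi(g)\psi(aga)\Big)^2\le\mathbf E_a\sum_{g,g'}\varphi(g)\varphi(g')\psi(aga)\psi(ag'a).$$
The terms with $g=g'$ contribute at most $\max_{g,h}\Pr(aga=h)$, which is at most $\rho$ by 2.3 and (4.3.1).

Group the other terms according to $z=gg'^{-1}\ne1$, noting that $(aga)(ag'a)^{-1}=aza^{-1}$. Define $\Phi\ge0$ by $\Phi(z)^2=\sum_{gg'^{-1}=z}\varphi(g)^2\varphi(g')^2$, and define $\Psi$ from $\psi$ in the same way. These are unit vectors. By the Cauchy–Schwarz inequality the terms in question contribute at most $\mathbf E_a\sum_{z\ne1}\Phi(z)\Psi(aza^{-1})\le\rho$. This proves 4.3.2.

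**Definition 4.4.** A *ladder* of length $j$ with *offset* $D\in\Gamma$ is a pair $(w,w')$ of normal words of length $j$, with different first letters, such that $w=w'D$ in $\Gamma$. Note that $w$ and $D$ determine $w'$.

**Lemma 4.5 (Ladder Lemma).** *For each integer $\gamma\ge1$ there are $j$ and $k_0$, depending only on $\gamma,\delta,\varepsilon,Q$, such that if $k\ge k_0$ then fewer than $k^{j-\gamma}$ ladders of length $j$ have any given offset.*

*Proof.* Choose an integer $t$ with $\kappa t>8\gamma$, and put $j=4t^2+2\gamma$. Suppose that at least $k^{j-\gamma}$ ladders have offset $D$, and fix a word of length $2j$ representing $D$.

Call a position of $w$ *stale* if its generator occurs in the word for $D$, or earlier in $w$. Only $O_j(k^{j-\gamma-1})$ words have more than $\gamma$ stale positions, and we discard them. In each remaining $w$ we can select $j-2\gamma$ positions whose generators occur nowhere else in $w$ or $D$. By irredundancy each of these generators occurs in $w'$. Choosing one occurrence of each gives an injection $\pi$ from the selected positions of $w$ to the positions of $w'$, with corresponding letters equal or inverse.

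Fix the selected positions, the injection $\pi$ and the signs, at a cost of a factor $O_j(1)$. Fix also the other $2\gamma$ letters of each of the two words, at a cost of $(2k)^{4\gamma}$. For the best choice, filling the selected positions at random produces a ladder with offset $D$ with probability at least $k^{-4\gamma}$, provided that $k$ is large.

By the Erdős–Szekeres theorem, $\pi$ is monotone on some $2t$ of the selected positions. We may fix the letters in the other selected positions without decreasing the probability. Then
$$w=c_0a_1c_1\cdots a_{2t}c_{2t},$$
where the words $c_e$ are fixed and the $a_e$ are independent and uniform in $A$. Let $P\ge k^{-4\gamma}$ be the probability of obtaining a ladder with offset $D$.

Consider first the case in which $\pi$ is increasing. Then $w'=d_0a_1^{\pm1}d_1\cdots a_{2t}^{\pm1}d_{2t}$, with fixed signs and fixed words $d_e$. Set
$$g_1=d_0^{-1}c_0,\qquad g_{e+1}=d_e^{-1}a_e^{\mp1}g_ea_ec_e.$$
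For a ladder we have $g_{2t+1}=D$. We also have $g_e\ne1$ for $e\ge2$, since non-empty prefixes of $w$ and $w'$ are distinct normal words. By 4.3, each step acts on functions supported in $\Gamma-\{1\}$ with norm at most $\sqrt{2\rho}$. Conditioning on $a_1$, we obtain $P\le(2\rho)^{(2t-1)/2}$.

Now consider the case in which $\pi$ is decreasing. The relation $w=w'D$ takes the form $X_1X_2=Y_2Y_1$, where $X_1=c_0a_1\cdots a_tc_t$ and $Y_1$ depend only on $a_1,\dots,a_t$, while $X_2$ and $Y_2$ depend only on the other variables. Let $(\tilde X_2,\tilde Y_2)$ be an independent copy of $(X_2,Y_2)$. By the Cauchy–Schwarz inequality, the relation holds for both copies with probability at least $P^2$. When it does,
$$X_1(X_2\tilde X_2^{-1})X_1^{-1}=Y_2\tilde Y_2^{-1}.$$
Then either $X_2=\tilde X_2$, or by 2.3 the element $X_1$ lies on a line determined by variables independent of $X_1$. Hence (4.3.1) gives $P^2\le2\rho^t$.

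In both cases Lemma 4.2 gives $P<k^{-4\gamma}$ for large $k$, a contradiction. ∎

## 5. Proof of the Main Theorem

We begin by selecting the generators whose words will be counted.

**Lemma 5.1.** *Let $S\subset\Gamma$ be finite, and suppose that $r=\operatorname{rank}\langle S\rangle$ exceeds a suitable constant. Then there are sets $W\subset T\subset S$ such that, with $k=|T|$:*

1. *$T$ is irredundant, $k\ge r$, and $|W|\le2(k-r)$;*
2. *each line contains at most $4\sqrt k$ elements of $T$, and at most $2Q+2$ elements of $T-W$.*

*Proof.* We may assume that $S$ is irredundant. Put $\mu=\lceil3\sqrt r\rceil$, and consider the subsets of $S$ having at most $\mu$ points on each line. If one of them has $2r$ elements, take it for both $T$ and $W$.

Otherwise let $T$ be a maximal such subset, so that $k<2r$. Each element of $S-T$ lies on a *full* line, that is, a line containing $\mu$ points of $T$. There are at most $\mu/2$ full lines. Indeed, since two lines meet in at most one point, $\lfloor\mu/2\rfloor+1$ full lines would contain more than $\mu^2/4\ge2r$ points of $T$.

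List the full lines. Each contains at least $\mu/2\ge2Q+2$ points of $T$ that are not on earlier lines. Extend the list for as long as some line contains at least $2Q+2$ such new points, and let $W$ be the set of points of $T$ on the listed lines.

There are at most $|W|/(2Q+2)$ listed lines. Together with $T-W$ they cover $S$, and the points of $S$ on any one of them generate a group of rank at most $Q+1$. Hence $r\le(k-|W|)+|W|/2$. Both assertions follow. ∎

**Lemma 5.2.** *Let $T$ and $W$ be as in Lemma 5.1. For $l\ge2$, let $F_l$ be the number of words of length $l$ that are not normal, but whose proper subwords are all normal. Then*
$$F_l=O_l\big(k^{l-1}(1+|W|/\sqrt k)\big).$$

*Proof.* Only $O_l(k^{l-1})$ words repeat a generator. Let $u$ be a word of the given kind with $l$ distinct generators, and let $v$ be its normal form. By irredundancy each of these generators occurs in $v$. Since $v$ has length at most $l$, it is obtained from $u$ by a signed permutation of the letters. We fix this signed permutation, at a cost of $O_l(1)$.

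Choose a position in $u$, and write $u=u'au''$ and $v=v'a^{\pm1}v''$. When the other letters are given, the possible values of $a$ lie on a line. For the negative sign this follows at once from 2.3. For the positive sign it follows from 2.3 provided that $v'^{-1}u'\ne1$. But $u',u'',v',v''$ are normal, so $u'=v'$ in $\Gamma$ would make $u$ and $v$ the same word.

Thus $O_l(k^{l-1})$ of our words involve a generator from $T-W$. The others number $O_l(|W|^{l-1}\sqrt k)$, and $|W|^{l-1}\sqrt k\le k^{l-1}|W|/\sqrt k$. ∎

In view of 2.2, Main Theorem 1.1 is a consequence of the following statement.

**Theorem 5.3.** *There is a constant $C$ such that $\omega(S)\ge2\operatorname{rank}\langle S\rangle-C$ for every finite set $S\subset\Gamma$.*

*Proof.* Since $\omega(S)\ge1$, we may assume that $r=\operatorname{rank}\langle S\rangle$ exceeds any given constant. Take $T,W,k$ from Lemma 5.1, so that Section 4 applies. An integer constant $m$ will be specified below, and $r$ is assumed large in terms of $m$.

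Let $\sigma_\nu$ be the number of normal words of length $\nu$ in $A=T\cup T^{-1}$. We will prove by induction that, for a constant $C_0$,
$$\sigma_{\nu+1}\ge(k+r-C_0)\,\sigma_\nu.\tag{5.3.1}$$
This suffices, because it gives $\omega(S)\ge\omega(T)\ge2r-C_0$.

The case $\nu=0$ is clear. Let $\nu\ge1$, and assume (5.3.1) for all smaller values. As we may take $r\ge C_0$, we have $\sigma_{\nu-l}\le k^{-l}\sigma_\nu$ for $0\le l\le\nu$.

There are $(2k-1)\sigma_\nu$ reduced words consisting of a letter followed by a normal word of length $\nu$. Call such a word a *failure* if it is not normal. A failure is *short* if it has a non-normal prefix of length at most $m$, and is *long* otherwise.

The shortest non-normal prefix of a failure is one of the words counted in Lemma 5.2, and the rest of the failure is normal. Since $|W|\le2(k-r)$ and $k$ is large, the number of short failures is at most
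$$\sum_{l=2}^mF_l\,k^{1-l}\sigma_\nu\le\big(O_m(1)+(k-r)\big)\sigma_\nu.$$
To prove (5.3.1), it is therefore enough to show that there are at most $\sigma_\nu$ long failures.

Assume the contrary. Then $\nu\ge m$, and there is a set $\Omega$ of at least $\sigma_\nu/(2k)$ long failures with a common first letter. Distinct elements of $\Omega$ have distinct values in $\Gamma$. Choose $u\in\Omega$ uniformly, and let $v$ be its normal form. The length of $v$ lies between $\nu-1$ and $\nu+1$. The first letters of $u$ and $v$ differ, since otherwise their remaining parts would be normal words with the same value, and $u$ would be the word $v$.

For $1\le l<m$ write $u=u_ly_l$ and $v=v_ly'_l$, where $u_l,v_l\in A^l$ are the prefixes of length $l$. Put
$$D_l=v_l^{-1}u_l,\qquad\text{so that}\qquad D_ly_l=y_l'.$$
The elements $y_l,y_l'$ lie in the ball $B$ of radius $\nu+1-l$ in $\langle T\rangle$. By the induction hypothesis,
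$$|A^l||B|\le(2k)^l\cdot2k^{1-l}\sigma_\nu\le k^3|\Omega|.$$
Each of the pairs $(u_l,y_l)$ and $(v_l,y'_l)$ determines $u$, and so takes any given value with probability at most $k^3/(|A^l||B|)$. In particular, the laws of $u_l$ and $v_l$ are at most $k^3$ times the uniform law on $A^l$. Together with 2.3, (4.3.1) and Lemma 4.2, this gives:

**5.3.2.** *Let $z$ be the subword occupying $c$ given consecutive positions in $u_{m-1}$ or in $v_{m-1}$. For fixed $E_1,E_2\in\mathcal E$, the probability that $zE_2z^{-1}=E_1$ is at most $k^{3-\kappa c}$.*

In the next two claims it is essential that the exponents do not depend on $l$, $j$ or $m$. We first claim:

**5.3.3.** *For each $\gamma\ge0$ there is an integer $\gamma^*$, depending only on $\gamma,\delta,\varepsilon,Q$, with the following property. If $1\le l\le m-\gamma^*$, then every event of probability at least $k^{-\gamma}$ contains an event of probability at least $k^{-\gamma^*}$ on which $D_l$ lies on a fixed line.*

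To prove 5.3.3, apply Lemma 3.2 to the decompositions of $u$ and $v$ at the positions $l$, $l+c$ and $l+2c$ in turn, conditioning each time on the event already obtained. The resulting event has probability at least $k^{-\gamma'}$, where $\gamma'=O(\gamma+1)$ is independent of $l$ and $c$. We may therefore choose $c$ in advance so that $\kappa c\ge\gamma'+4$.

The same alternative of Lemma 3.2 occurs at two of the three positions, say $l_1<l_2$. The remaining argument is symmetric in $u$ and $v$, because inverses of lines are lines. So we may assume that $v_{l_1}E_1$ is a function of $u_{l_1}$, and that $v_{l_2}E_2$ is a function of $u_{l_2}$, for fixed $E_1,E_2\in\mathcal E$.

Write $v_{l_2}=v_{l_1}z$. By 5.3.2 we lose at most half of the event by requiring that $zE_2z^{-1}\ne E_1$. At a further cost of $(2k)^{4c}$, we fix the letters of $u$ and $v$ in the positions $l+1,\dots,l+2c$. Now $u_l$ determines both cosets $v_{l_1}E_1$ and $v_{l_1}(zE_2z^{-1})$. These are distinct lines through $v_{l_1}$. Hence $u_l$ determines $v_{l_1}$, and therefore $D_l$.

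Finally, apply Corollary 3.3 with $I=A^l$, with the map $u_l\mapsto D_l$ extended arbitrarily to $I$, and with $\mathcal S$ the set of pairs $(u_l,y_l)$ occurring in our event. The corollary applies because $D_ly_l\in B$. It yields the required line, at the cost of a power of $k$ bounded in terms of $\gamma$. Taking $\gamma^*>2c$ large enough proves 5.3.3.

Next we claim:

**5.3.4.** *There is an integer constant $\gamma$ such that, if $1\le j\le m-\gamma$, then $D_j$ is constant on an event of probability at least $k^{-\gamma}$.*

To prove 5.3.4, apply 5.3.3 at the position $j$ and then at $j+c$. We obtain an event of probability at least $k^{-\gamma'}$ on which $D_j\in g_1E_1$ and $D_{j+c}\in g_2E_2$, for two fixed lines. The constant $\gamma'$ is independent of $j$ and $c$, and we again choose $c$ with $\kappa c\ge\gamma'+4$.

Write $u_{j+c}=u_jz$ and $v_{j+c}=v_jz'$, so that $D_j=z'D_{j+c}z^{-1}$. By 5.3.2 we may require that $zE_2z^{-1}\ne E_1$, losing at most half of the event. We then fix $z$ and $z'$, at a cost of $(2k)^{2c}$. Now $D_j$ lies on the two distinct fixed lines $g_1E_1$ and $(z'g_2z^{-1})(zE_2z^{-1})$. This proves 5.3.4.

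With $\gamma$ as in 5.3.4, let $j$ be the length that Lemma 4.5 provides for the exponent $\gamma+3$, and define $m=j+\gamma$. Since $u$ is a long failure, $u_j$ is normal. Hence $(u_j,v_j)$ is a ladder with offset $D_j$. Each value of $u_j$ has probability at most $k^3(2k)^{-j}$, so the event of 5.3.4 gives at least $k^{j-\gamma-3}$ ladders with a common offset. This contradicts Lemma 4.5, and (5.3.1) is established. ∎

*Proof of Corollary 1.2.* Let $S$ be the finite set of elements represented by the given loops. A product of at most $\nu$ elements of $S\cup S^{-1}$ moves a lift of the base point by at most $\nu\lambda$, so $\omega(S)\le e^{h\lambda}$. Theorem 5.3, applied to the action of $\pi_1(M)$ on $\mathbf H^n$, gives $\omega(S)\ge2k-C$. The last assertion follows because $\pi_1(M)$ is generated by loops of length at most $2\operatorname{diam}M$ [15, 3.22]. ∎
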